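\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Semigroups generated by two parabolic elements]{Relations in semigroups generated by two parabolic elements}
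\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every rational $-4<\mu<0$, two distinct positive words in
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\ \mu&1\end{smallmatrix}\right)$
are equal. This settles the negative range of the non-freeness conjecture for semigroups generated by two parabolic elements, a statement stronger than the Lyndon--Ullman conjecture for groups. More generally, a parabolic and an elliptic element of $\GL_2(\Q)$ never generate a free semigroup.
Both results follow from a Kraft--McMillan inequality for free semigroups of rational matrices that are dense in $\PSL_2(\R)$, in which the norm appears with half the exponent given by the pigeonhole principle. Its proof combines the dimension theory of Furstenberg measures with a one-sided form of local spectral gap.
\end{abstract}

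\maketitle

\section{Introduction}
\subsection{Background and main results}
When do two parabolic matrices satisfy a relation in which no inverses occur? For $\lambda,\mu\in\C$ put
\begin{equation*}
    A_{\lambda} = \begin{pmatrix} 1 & \lambda \\ 0 & 1 \end{pmatrix},\qquad
    B_{\mu} = \begin{pmatrix} 1 & 0 \\ \mu & 1 \end{pmatrix}.
\end{equation*}
Let $G_{\lambda,\mu}$ be the group generated by $A_\lambda$ and $B_\mu$. Up to conjugation, a pair with $\lambda\mu\neq0$ depends only on the product $\lambda\mu$, so we take $\lambda=1$. Let $S_\mu$ be the semigroup generated by $A_1$ and $B_\mu$. We call $S_\mu$ \emph{free} if distinct positive words in these two generators are distinct matrices.

For real $\mu$, the ping-pong lemma shows that $G_{1,\mu}$ is free when $\lvert\mu\rvert\ge4$ \cite{sanov,brenner}, and that $S_\mu$ is free when $\mu\le-4$ or $\mu\ge1$. For rational $\mu\neq 0$, these ranges have been conjectured to be exact. For groups, the question goes back to Lyndon and Ullman \cite{lyndon}. Kim and Koberda \cite{kim-koberda} verified it for all numerators up to $27$ other than $24$, further families appear in \cite{beardon,buyalos,jang-yi}, and a conditional proof based on the Greenberg--Shalom hypothesis is given in \cite{bfmv}. The semigroups were studied by Brenner and Charnow \cite{brenner-charnow} and by Smilga \cite{smilga}, who records the conjecture that $S_\mu$ is non-free for every rational $\mu\in(-4,1)$ and verifies it along explicit sequences.

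The semigroup conjecture is the stronger of the two. Since $G_{1,\mu}=G_{1,-\mu}$, its negative range alone implies the whole conjecture for groups. In the other direction, a relator of the group need not give a relation in the semigroup, even if the group is arithmetic: $G_{1,1}=\SL_2(\Z)$, whereas $S_1$ is free.

Relations are usually found by solving the polynomial equation attached to a word with few \emph{syllables}, that is, maximal powers of one generator. Let $\sigma(G_{1,\mu})$ denote the least number of syllables in a nontrivial relator. Yaari \cite{yaari} showed that, as $\mu\to4$, every relator must contain a long power of $A_1B_\mu^{-1}$ or of $A_1^{-1}B_\mu$. In particular $\sigma(G_{1,\mu})\to\infty$, which suggests that a different method is needed. In this paper we obtain relations by counting, without exhibiting them. Our first main result is the following.

\begin{theorem}\label{two parabolics theorem}
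    For every rational $-4<\mu<0$, the semigroup $S_\mu$ is not free.
\end{theorem}

We do not settle the remaining range $0<\mu<1$ of the semigroup conjecture; see Section \ref{section discussion}. What we use about negative $\mu$ is that $A_1B_\mu$ is elliptic, and the result holds in that generality.

\begin{theorem}\label{elliptic theorem}
    Let $P,R\in\GL_2(\Q)$. Suppose that $P$ has a repeated eigenvalue and that $R$ has non-real eigenvalues. Then two distinct positive words in $P$ and $R$ are equal.
\end{theorem}

The conjecture for groups follows, with relators built from the subwords that were shown in \cite{yaari} to be unavoidable.

\begin{corollary}\label{group corollary}
    Let $0<\mu<4$ be rational and let $M,N\ge1$. Then $G_{1,\mu}=G_{1,-\mu}$ has a nontrivial relator $uv^{-1}$, where $u$ and $v$ are positive words in $A_1^M$ and $(A_1B_\mu^{-1})^N$.
\end{corollary}

These statements are consequences of a general inequality, for which we need some notation.

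\begin{definition}\label{definition code}
    A subset $E$ of a group is a \emph{code} if distinct nonempty positive words over $E$ have distinct products. Let $H=\PSL_2(\R)$, and let $H_\Q\subseteq H$ consist of the M\"obius transformations given by rational matrices of positive determinant. For $g\in H$, let $\|g\|$ be the Euclidean operator norm of a lift of $g$ to $\SL_2(\R)$. For $g\in H_\Q$, let $\Delta(g)$ be the determinant of a matrix with coprime integer entries that represents $g$.
\end{definition}

Note that $\|g^{-1}\|=\|g\|\ge1$, that the norm is submultiplicative, and that $\Delta(gg')$ divides $\Delta(g)\Delta(g')$. Counting integer matrices shows that every code $E\subseteq H_\Q$ satisfies $\sum_{g\in E}\|g\|^{-2}\Delta(g)^{-1}\le1$. Our second main result is that inside a dense free semigroup, the exponent of the norm can be halved.

\begin{theorem}\label{kraft theorem}
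    Let $\Sigma\subseteq H_\Q$ be a finite code, and suppose that the semigroup $S$ generated by $\Sigma$ is dense in $H$. Then every code $E\subseteq S$ satisfies
    \begin{equation}\label{eq kraft}
        \sum_{g\in E}\frac{1}{\|g\|\,\Delta(g)}\le 1.
    \end{equation}
\end{theorem}

The powers of a parabolic element have linearly growing norms and bounded $\Delta$. Theorem \ref{elliptic theorem} therefore comes down to the divergence of the harmonic series. Neither density nor rationality can be omitted.

\begin{example}
    The semigroup $S_1$ is free and discrete, and the sum in \eqref{eq kraft} diverges for the code $\{A_1^nB_1:n\ge1\}$. Next, let $\mu=-3+\sqrt2\in(-4,0)$. Its Galois conjugate is less than $-4$, so $S_\mu$ is free. Thus Theorems \ref{two parabolics theorem} and \ref{elliptic theorem} fail over $\Q(\sqrt2)$.
\end{example}

Finally, a short argument shows that words with boundedly many syllables cannot account for the relations on any interval. This answers the question on nowhere density in \cite[Section 4, item (2)]{yaari}.

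\begin{proposition}\label{syllable proposition}
    For every $k\in\N$, the set $\{0\neq\mu\in\C:\sigma(G_{1,\mu})\le k\}$ has countable closure. In particular, $\sigma(G_{1,\mu})$ is unbounded on the nonzero rationals of every open interval.
\end{proposition}

Let us describe the proof of Theorem \ref{kraft theorem}. If $g$ and $g'$ have norm about $T$, then $g'g$ is bounded when the direction of the long axis of $g$ is within $T^{-2}$ of the direction contracted by $g'$. From $N$ words of norm $T$ one thus expects $N^2/T^2$ bounded products. The same count underlies the study of intersections of Cantor sets of dimension above $1/2$ \cite{moreira-yoccoz}, and the fact that a parabolic element pushes the exponent above $1/2$ is due to Beardon \cite{beardon-exponent}.

In a semigroup the two families of directions need not meet at all. We show that the expected count is nevertheless attained, up to a subexponential factor, when $N\ge T^2$. This rests on theorems of Hochman and Solomyak \cite{hochman-solomyak} and of Boutonnet, Ioana and Salehi Golsefidy \cite{bisg}, the latter building on work of Bourgain and Yehudayoff \cite{bourgain-yehudayoff}. To remove the condition $N\ge T^2$, we mix a small amount of the given code into a family of nearly bounded words whose growth rate is maximal. If \eqref{eq kraft} failed, cancellation would produce a family that grows faster still.

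Section \ref{section cancellation} establishes the cancellation estimate for dense semigroups. The main results are proved in Section \ref{section results}, and Section \ref{section discussion} lists some questions that remain open.

\section{Cancellation in dense semigroups}\label{section cancellation}
The goal of this section is Proposition \ref{prop cancellation}, which converts many words of large norm into many words of small norm. We first state the two results from the literature on which it depends.

Let $\PP^1$ be the space of lines in $\R^2$, with the angle metric, and let $\lvert U\rvert$ denote the rotation invariant probability measure of $U\subseteq\PP^1$. We call a subgroup of $H$ \emph{non-elementary} if it is unbounded and preserves no nonempty finite subset of $\PP^1$. Whenever an element of $H$ is applied to a vector, we use either of its lifts to $\SL_2(\R)$.

Let $X\subseteq H$ be a finite set generating a non-elementary group, and let $g_1,g_2,\dots$ be independent and uniformly distributed in $X$. By Furstenberg's theory \cite[Part A, Chapter II]{bougerol-lacroix}, there is a \emph{Lyapunov exponent} $\chi>0$ such that, for every fixed vector $v\ne0$,
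\begin{equation}\label{eq lyapunov}
    \tfrac1n\log\|g_1\cdots g_n\|\to\chi\qquad\text{and}\qquad \tfrac1n\log\|g_1\cdots g_nv\|\to\chi
\end{equation}
in probability. Moreover, there is a random line $z=z(g_1,g_2,\dots)$ satisfying
\begin{equation}\label{eq equivariance}
    z(g_1,g_2,\dots)=g_1\,z(g_2,g_3,\dots)
\end{equation}
almost surely. Its law $\nu$ is the \emph{Furstenberg measure} of $X$.

\begin{theorem}[Hochman--Solomyak \cite{hochman-solomyak}]\label{theorem HS}
    Suppose in addition that $X\subseteq H_\Q$ and that $X$ is a code. Then for $\nu$-almost every $z$,
    \[\lim_{\rho\to0}\frac{\log\nu(\{z':\angle(z,z')\le\rho\})}{\log\rho}=\min\Big\{1,\frac{\log\lvert X\rvert}{2\chi}\Big\}.\]
\end{theorem}

The theorem is proved in \cite{hochman-solomyak} for finitely many matrices in $\SL_2(\R)$ with algebraic entries, with the random walk entropy in the numerator. Lifts of elements of $H_\Q$ have algebraic entries, and for a code this entropy equals $\log\lvert X\rvert$.

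Put $D=\{g\in H:\|g\|\le3\}$ and $D_0=\{g\in H:\|g\|\le2\}$. Let $m$ be the Haar measure of $H$, normalized so that $m(D)=1$. It is both left and right invariant, and the boundaries of $D$ and $D_0$ are null. Since the adjoint action of $H_\Q$ is given by rational matrices, the following is a special case of \cite[Theorem A]{bisg}.

\begin{theorem}[Boutonnet--Ioana--Salehi Golsefidy]\label{theorem BISG}
    Let $\Gamma\le H_\Q$ be a subgroup that is dense in $H$. There are a finite set $F_0\subseteq\Gamma$ and a constant $C_0$ such that every $\xi\in L^2(H)$ with $\int_{D_0}\xi\,dm=0$ satisfies
    \[\|\xi\|_{L^2(D_0)}\le C_0\sum_{\gamma\in F_0}\|\xi(\gamma\,\cdot)-\xi\|_{L^2(D_0)}.\]
\end{theorem}

We need an expansion property that uses only the elements of a given semigroup. The next lemma obtains it by showing that a set which is almost invariant under the semigroup is almost invariant under the group.

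\begin{lemma}\label{lemma expansion}
    Let $S\subseteq H_\Q$ be a subsemigroup that is dense in $H$. There are $c>0$ and a finite set $F\subseteq S\cup\{1\}$ containing $1$ such that
    \[m(FE\cap D)\ge(1+c)\,m(E)\]
    for every measurable $E\subseteq D$ with $m(E)\le2/3$.
\end{lemma}
\begin{proof}
    Suppose not. Exhausting the countable set $S\cup\{1\}$ by finite sets, we find $E_n\subseteq D$ whose measures $m_n=m(E_n)$ lie in $(0,2/3]$, such that
    \begin{equation}\label{eq forward invariance}
        m\big((sE_n\cap D)\setminus E_n\big)=o(m_n)\qquad\text{for every }s\in S.
    \end{equation}

    \emph{Step 1: the probability measures $\omega_n=m_n^{-1}m|_{E_n}$ converge weakly to $m|_D$.}
    Let $\omega$ be a subsequential limit. If $f\ge0$ is continuous and supported in $D$, then \eqref{eq forward invariance} gives
    \begin{equation}\label{eq subinvariance}
        \int f(gx)\,d\omega(x)\le\int f\,d\omega
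    \end{equation}
    for every $g\in S$, and hence, by density, for every $g\in H$. Let $V$ be a small symmetric compact neighborhood of $1$. Choose a continuous $\psi\ge0$ supported in $V$ with $\int\psi\,dm=1$, and put $\phi(g)=\int\psi(g^{-1}x)\,d\omega(x)$. Then $\int\phi\,dm=1$, and $\phi$ vanishes outside $DV$. By \eqref{eq subinvariance}, $\phi$ attains its maximum at every point of $\{g:gV\subseteq D\}$. As $V$ shrinks to $\{1\}$, the measures of these two sets tend to $1$, so $\phi\to\one_D$ in $L^1$. At the same time $\phi\,m\to\omega$ weakly. Therefore $\omega=m|_D$.

    \emph{Step 2: for every $s\in S\cup S^{-1}$,}
    \begin{equation}\label{eq two sided}
        m\big(\{x\in D\cap s^{-1}D:\one_{E_n}(sx)\ne\one_{E_n}(x)\}\big)=o(m_n).
    \end{equation}
    The sets for $s$ and $s^{-1}$ are translates of each other, so assume $s\in S$. The set in \eqref{eq two sided} is the symmetric difference of $E_n\cap s^{-1}D$ and $s^{-1}(E_n\cap sD)$. By \eqref{eq forward invariance}, the first of these is contained in the second up to a set of measure $o(m_n)$. By Step 1, both have measure $(m(D\cap sD)+o(1))m_n$. This proves \eqref{eq two sided}.

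    \emph{Step 3: for every $\gamma$ in the group $\Gamma$ generated by $S$,}
    \begin{equation}\label{eq group invariance}
        m\big(\{x\in D_0\cap\gamma^{-1}D_0:\one_{E_n}(\gamma x)\ne\one_{E_n}(x)\}\big)=o(m_n).
    \end{equation}
    We claim that $\gamma=s\,u_k\cdots u_1$, where $s\in S$, $k\geq 0$, $u_i\in S\cup S^{-1}$ and $\prod_i\|u_i\|<3/2$. The set of elements with such a factorization contains $S$ and is preserved by left multiplication by $S$. It is also preserved by left multiplication by $t^{-1}$ for $t\in S$. Indeed,
    \[t^{-1}s=x\,(ytx)^{-1}(ys),\]
    and by density we can choose first $y\in S$ and then $x\in S$ so that $\|ys\|$ and $\|ytx\|$ are as close to $1$ as we wish. The claim follows. Now if $x\in D_0\cap\gamma^{-1}D_0$, then all of the points $x,\ u_1x,\ \dots,\ u_k\cdots u_1x,\ \gamma x$ lie in $D$. Applying \eqref{eq two sided} to each factor gives \eqref{eq group invariance}.

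    \emph{Step 4: contradiction.}
    Let $F_0$ be given by Theorem \ref{theorem BISG}, and let $K=D_0\cup F_0D_0$. Since $K$ is compact and $\Gamma$ is dense, there is a measurable map $\theta:K\to\Gamma$ with finitely many values such that $\theta(x)x\in D_0$ for all $x\in K$, and $\theta=1$ on $D_0$. Put $a_n=m(E_n\cap D_0)/m(D_0)$, so that $a_n=(1+o(1))m_n$ by Step 1. Define
    \[\xi_n(x)=\one_{E_n}(\theta(x)x)-a_n\quad\text{for }x\in K,\]
    and $\xi_n=0$ outside $K$. Then $\xi_n$ has integral zero over $D_0$, and for large $n$,
    \[\|\xi_n\|_{L^2(D_0)}^2=m(D_0)\,a_n(1-a_n)\ge\tfrac14m(D_0)\,m_n.\]
    On the other hand, let $\gamma\in F_0$. Applying \eqref{eq group invariance} to the finitely many elements $\theta(\gamma x)\gamma$, $x\in D_0$, we get $\|\xi_n(\gamma\,\cdot)-\xi_n\|_{L^2(D_0)}^2=o(m_n)$. This contradicts Theorem \ref{theorem BISG}.
\end{proof}

\begin{corollary}\label{corollary connector}
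    Let $S$ be as in Lemma \ref{lemma expansion}. There is a constant $C$ with the following property. If $0<\rho\le1/2$ and $U,V\subseteq\PP^1$ have measure at least $\rho$, then some $s\in S\cup\{1\}$ satisfies
    \[\|s\|\le9,\qquad\Delta(s)\le\rho^{-C}\qquad\text{and}\qquad\lvert sU\cap V\rvert\ge\rho^{C}.\]
\end{corollary}
\begin{proof}
    Fix a line $z_0$, and for $W\subseteq\PP^1$ let $\widetilde W=\{g\in D:gz_0\in W\}$. Since $D$ is invariant under left multiplication by rotations, $m(\widetilde W)=\lvert W\rvert$. Let $F$ and $F'$ be the sets given by Lemma \ref{lemma expansion} for the semigroups $S$ and $S^{-1}$. Iterating the lemma, we find $k=O(\log(1/\rho))$ such that $F^k\widetilde U\cap D$ and $(F')^k\widetilde V\cap D$ both have measure greater than $2/3$. Their intersection has measure at least $1/3$, so there are $f\in F^k$ and $f'\in(F')^k$ with
    \[m(f\widetilde U\cap f'\widetilde V)\ge\tfrac13\big(\lvert F\rvert\,\lvert F'\rvert\big)^{-k}.\]
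    Let $s=(f')^{-1}f\in S\cup\{1\}$. It is a product of $2k$ elements of a fixed finite set, so $\log\Delta(s)=O(k)$. Since $sD$ meets $D$, we have $\|s\|\le9$. Finally, every $g\in s\widetilde U\cap\widetilde V$ lies in $D$ and satisfies $gz_0\in sU\cap V$. Hence $\lvert sU\cap V\rvert\ge m(s\widetilde U\cap\widetilde V)=m(f\widetilde U\cap f'\widetilde V)$.
\end{proof}

For the rest of this section, let $\Sigma$ and $S$ be as in Theorem \ref{kraft theorem}. Each element of $S$ is a unique word over $\Sigma$, and so has a well defined length.

\begin{definition}
    A \emph{block} is a nonempty subset $X\subseteq S$ whose elements all have the same length. We write
    \[h(X)=\log\lvert X\rvert,\qquad r(X)=\max_{g\in X}\log\|g\|,\qquad\ell(X)=\max_{g\in X}\log\Delta(g).\]
\end{definition}

Every block is a finite code. If $X$ and $Y$ are blocks, then so is the product set $XY$, and
\begin{equation}\label{eq products}
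\begin{gathered}
    h(XY)=h(X)+h(Y),\\
    r(XY)\le r(X)+r(Y),\qquad\ell(XY)\le\ell(X)+\ell(Y).
\end{gathered}
\end{equation}

We can now state the cancellation estimate. It says that the norm of a sufficiently large block can be removed almost entirely, at the cost of subtracting $r$ from $h$.

\begin{proposition}\label{prop cancellation}
    Let $X$ be a block that generates a non-elementary group and satisfies $h(X)\ge2r(X)$. Then for every $\eps>0$ and all sufficiently large $n$, there is a block $Y$ with
    \[h(Y)\ge2n\big(h(X)-r(X)-\eps\big),\qquad r(Y)\le2n\eps,\qquad\ell(Y)\le2n\big(\ell(X)+\eps\big).\]
\end{proposition}
\begin{proof}
    It suffices to prove the inequalities with $O(\eps)$ in place of $\eps$. Throughout, implied constants depend only on $S$ and $X$, and $n$ is large in terms of $\eps$. Let $\chi$ and $\nu$ be the Lyapunov exponent and Furstenberg measure of $X$. Then $0<\chi\le r(X)$, so $\log\lvert X\rvert\ge2\chi$ and the limit in Theorem \ref{theorem HS} equals $1$.

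    Put $M=\lceil e^{2\chi n}\rceil$, and partition $\PP^1$ into $M$ arcs of measure $1/M$. We say that $g\in H$ \emph{points at} an arc $I$ of this partition if
    \[\|g\|\le e^{(\chi+\eps)n}\qquad\text{and}\qquad\|g^{-1}v\|\le e^{-(\chi-\eps)n}\]
    for some unit vector $v$ spanning a line in $I$. Two such vectors $v_1,v_2$ for the same $g$ satisfy
    \[\lvert v_1\wedge v_2\rvert=\lvert g^{-1}v_1\wedge g^{-1}v_2\rvert\le e^{-2(\chi-\eps)n}.\]
    Hence each $g$ points at only $O(e^{2\eps n})$ arcs.

    \emph{Many arcs are pointed at by many words.}
    Let $g=g_1\cdots g_n$ and $z=z(g_1,g_2,\dots)$ be as at the beginning of the section, and let $I(z)$ be the arc containing $z$. Consider the event
    \[\Omega=\big\{g\text{ points at }I(z),\text{ and }\nu(I(z))\le e^{\eps n}/M\big\}.\]
    Its probability tends to $1$ as $n\to\infty$. For the second condition, this follows from Theorem \ref{theorem HS}. For the first, let $w$ be a unit vector spanning $z(g_{n+1},g_{n+2},\dots)$. By \eqref{eq equivariance}, the unit vector $v=gw/\|gw\|$ spans $z$, and $\|g^{-1}v\|=1/\|gw\|$. Since the line of $w$ has law $\nu$ and is independent of $g$, the assertion follows from \eqref{eq lyapunov} and dominated convergence.

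    Let $p_I$ be the probability of $\Omega\cap\{z\in I\}$. Then $p_I\le e^{\eps n}/M$ for every $I$, and $\sum_Ip_I\ge1/2$. The arcs with $p_I<1/(4M)$ contribute at most $1/4$ to this sum. The family $\mathcal I$ of the remaining arcs therefore has at least $\frac14Me^{-\eps n}$ members. As $g$ is uniformly distributed on the $\lvert X\rvert^n$ elements of $X^n$, each $I\in\mathcal I$ is pointed at by at least $\lvert X\rvert^n/(4M)$ of them.

    The set $X^{-1}$ is also a code. It generates the same group and has the same Lyapunov exponent, because $\|g^{-1}\|=\|g\|$. The same argument thus gives a family $\mathcal J$ of at least $\frac14Me^{-\eps n}$ arcs, each of which is pointed at by $(g')^{-1}$ for at least $\lvert X\rvert^n/(4M)$ elements $g'\in X^n$.

    \emph{Matching the arcs.}
    Apply Corollary \ref{corollary connector} to $U=\bigcup\mathcal I$ and $V=\bigcup\mathcal J$, with $\rho=\frac14e^{-\eps n}$. We obtain $s\in S\cup\{1\}$ with $\|s\|\le9$, $\Delta(s)\le e^{O(\eps n)}$ and $\lvert sU\cap V\rvert\ge e^{-O(\eps n)}$. Since each arc has measure $1/M$, at least $Me^{-O(\eps n)}$ pairs $(I,J)\in\mathcal I\times\mathcal J$ satisfy $sI\cap J\neq\emptyset$.

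    Let $Y$ be the set of products $g'sg$ with $g,g'\in X^n$ such that, for one of these pairs $(I,J)$, the element $g$ points at $I$ and $(g')^{-1}$ points at $J$. Then $Y$ is a block, and distinct pairs $(g',g)$ give distinct products because $\Sigma$ is a code. Each $(g',g)$ arises from $O(e^{4\eps n})$ pairs $(I,J)$, so
    \[\lvert Y\rvert\ge Me^{-O(\eps n)}\Big(\frac{\lvert X\rvert^n}{4M}\Big)^2\ge\exp\Big(2n\big(h(X)-\chi-O(\eps)\big)\Big).\]
    As $\chi\le r(X)$, this is the required bound on $h(Y)$. The bound on $\ell(Y)$ follows from the bound on $\Delta(s)$.

    \emph{The products have small norm.}
    Let $g'sg\in Y$, with associated arcs $I$ and $J$. Choose unit vectors $v$ and $v'$, spanning lines in $I$ and $J$, such that $\|g^{-1}v\|$ and $\|g'v'\|$ are at most $e^{-(\chi-\eps)n}$. Since $\|s\|\le9$ and $sI$ meets $J$, we have $\lvert sv\wedge v'\rvert=O(1/M)$. Given a unit vector $u$, write $gu=av+bv^\perp$. Then
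    \[\lvert a\rvert\le e^{(\chi+\eps)n}\qquad\text{and}\qquad\lvert b\rvert=\lvert gu\wedge v\rvert=\lvert u\wedge g^{-1}v\rvert\le e^{-(\chi-\eps)n}.\]
    Hence $sgu=a'v'+b'(v')^\perp$, where
    \[\lvert a'\rvert\le9e^{(\chi+\eps)n}\qquad\text{and}\qquad\lvert b'\rvert=O\big(\lvert a\rvert/M+\lvert b\rvert\big)=O\big(e^{-(\chi-\eps)n}\big).\]
    It follows that $\|g'sgu\|\le\lvert a'\rvert\,\|g'v'\|+\lvert b'\rvert\,\|g'\|=O(e^{2\eps n})$, which is the required bound on $r(Y)$.
\end{proof}

\section{Proofs of the main results}\label{section results}
We first prove Theorem \ref{kraft theorem}, keeping the notation $\Sigma$ and $S$, and then return to parabolic elements. It is convenient to record only the limiting proportions between the three quantities attached to a block.

\begin{definition}
    A triple $(h,r,\ell)\in[0,\infty)^3$ is \emph{admissible} if for every $\eps>0$ there are a block $X$ and a number $t>0$ such that
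    \begin{equation}\label{eq admissible}
        h(X)\ge t(h-\eps),\qquad r(X)\le t(r+\eps),\qquad\ell(X)\le t(\ell+\eps).
    \end{equation}
\end{definition}

For every block $X$, the triple $(h(X),r(X),\ell(X))$ is admissible. The set of admissible triples is closed and invariant under positive scaling. It is also closed under addition. Indeed, if $(X,t)$ and $(X',t')$ satisfy \eqref{eq admissible} for two triples, then by \eqref{eq products} the block $X^{\lfloor T/t\rfloor}(X')^{\lfloor T/t'\rfloor}$ and the number $T$ satisfy it for their sum, with $3\eps$ in place of $\eps$, once $T$ is large.

\begin{lemma}\label{lemma admissible}
    The following hold.
    \begin{enumerate}
        \item Every admissible triple satisfies $h\le2r+\ell$.
        \item Some admissible triple satisfies $h>2r$.
        \item If $(h,r,\ell)$ is admissible and $h>2r$, then $(h-r,0,\ell)$ is admissible.
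    \end{enumerate}
\end{lemma}
\begin{proof}
    (1) Let $X$ be a block, let $\eps>0$, and put $L=e^{r(X)+\ell(X)/2}$. Each $g\in X$ is represented by an integer matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $\Delta(g)\le L^2$, whose entries are at most $\|g\|\sqrt{\Delta(g)}\le L$ in absolute value. All prime factors of $\Delta(g)$ divide $\prod_{x\in\Sigma}\Delta(x)$, so there are $O(L^\eps)$ possible determinants. Fix one of them. If $bc\ne0$, there are $O(L^2)$ choices of $(a,d)$, and then $O(L^\eps)$ choices of $(b,c)$ by the divisor bound. If $bc=0$, there are $O(L)$ choices of $(b,c)$ and $O(L^\eps)$ choices of $(a,d)$. Thus $\lvert X\rvert=O(L^{2+2\eps})$, with a constant depending only on $\Sigma$ and $\eps$. Applying this to $X^n$, and letting $n\to\infty$ and then $\eps\to0$, gives $h(X)\le2r(X)+\ell(X)$. This inequality passes to admissible triples.

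    (2) By density, $S$ contains non-commuting elements $a,b$ of norm less than $2^{1/4}$. The block $X=\{ab,ba\}$ has $h(X)=\log2>2r(X)$.

    (3) We first construct a block $Z$ such that $XZ$ generates a non-elementary group for every block $X$. Consider the quadruples $(a,b,c,d)\in H^4$ for which
    \[(dc)^{-1}cd\qquad\text{and}\qquad(cd)^{-1}(ba)^{-1}ab\,cd\]
    are hyperbolic and have no common fixed point. They form an open set. This set is nonempty: take $c,d$ with hyperbolic commutator, and let $(a,b)$ be a generic conjugate of $(c,d)$. By density it contains a quadruple from $S$, and we put $Z=\{ab,ba\}\{cd,dc\}$. Both displayed elements lie in $Z^{-1}Z$, and hence in the group generated by $XZ$. That group is therefore non-elementary.

    Now let $\eps>0$ be small, and choose $(X,t)$ as in \eqref{eq admissible}. Replacing $(X,t)$ by $(X^kZ,kt)$ for large $k$, we may assume that $X$ generates a non-elementary group and that \eqref{eq admissible} holds with $2\eps$ in place of $\eps$. Since $h>2r$ and $\eps$ is small, $h(X)\ge2r(X)$. Proposition \ref{prop cancellation}, applied with $t\eps$ in place of $\eps$, gives a block $Y$ with
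    \[h(Y)\ge2nt(h-r-5\eps),\qquad r(Y)\le2nt\eps,\qquad\ell(Y)\le2nt(\ell+3\eps).\]
    As $\eps$ is arbitrarily small, $(h-r,0,\ell)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kraft theorem}]
    By parts (2) and (3) of Lemma \ref{lemma admissible}, there is an admissible triple $(h_0,0,\ell_0)$ with $h_0>0$, and $\ell_0>0$ by part (1). Hence the number
    \[\kappa=\sup\{h:(h,0,1)\text{ is admissible}\}\]
    is positive. By part (1) it is at most $1$. Since the set of admissible triples is closed, $(\kappa,0,1)$ is admissible.

    Let $X$ be any block, and write $(h,r,\ell)=(h(X),r(X),\ell(X))$. For $\eta>0$, the triple
    \[(\kappa,0,1)+\eta\,(h,r,\ell)=(\kappa+\eta h,\ \eta r,\ 1+\eta\ell)\]
    is admissible. If $\eta$ is small, then $\kappa+\eta h>2\eta r$, so part (3) shows that $(\kappa+\eta(h-r),0,1+\eta\ell)$ is admissible. By the definition of $\kappa$, this forces $\kappa+\eta(h-r)\le\kappa(1+\eta\ell)$. Thus $h-r\le\kappa\ell\le\ell$, that is,
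    \begin{equation}\label{eq block inequality}
        \lvert X\rvert\le e^{r(X)+\ell(X)}\qquad\text{for every block }X.
    \end{equation}

    We finish with McMillan's device of taking powers \cite{mcmillan}. We may assume that the code $E$ is finite. Let $K$ be the sum in \eqref{eq kraft}. Expand $K^n$ as a sum over $n$-tuples $(g_1,\dots,g_n)$ of elements of $E$, and group the tuples according to the number of occurrences of each element. There are at most $(n+1)^{\lvert E\rvert}$ classes. Within one class, the products $g_1\cdots g_n$ are distinct and have the same length over $\Sigma$, so they form a block $X$. The number $W=\prod_i\|g_i\|\Delta(g_i)$ is constant on the class, and $e^{r(X)+\ell(X)}\le W$. By \eqref{eq block inequality}, the class contributes $\lvert X\rvert/W\le1$ to $K^n$. Hence $K^n\le(n+1)^{\lvert E\rvert}$ for every $n$, and so $K\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic theorem}]
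    If $P$ is scalar then $PR=RP$, so assume that it is not. Then $P=c(I+N)$, where $c\in\Q^\times$ and $N$ is a nonzero rational nilpotent matrix. Both $P$ and $R$ have positive determinant. Let $\overline P$ and $\overline R$ be their images in $H_\Q$; the first is parabolic and the second is elliptic.

    Suppose that $\{\overline P,\overline R\}$ is a code, and let $S$ be the semigroup it generates. We show that the closure $\overline S$ is all of $H$. Since $\overline R$ has infinite order, $\overline S$ contains the full group $K$ of rotations about the fixed point $o$ of $\overline R$ in the hyperbolic plane. As $k$ runs through $K$, the distance from $o$ to $\overline Pk\overline Po$ takes every value between $0$ and $2\,d(o,\overline Po)>0$. A double coset $KgK$ is determined by $d(o,go)$, so the set $K\overline PK\overline PK\subseteq\overline S$ is a neighborhood of $1$. Since $H$ is connected, every neighborhood of $1$ generates it as a semigroup, and so $\overline S=H$.

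    The set $E=\{\overline P^{\,n}\overline R:n\ge1\}$ is a code in $S$. The element $\overline P^{\,n}$ is represented by $I+nN$, which has determinant $1$, norm $O(n)$ and bounded denominators. Hence $\|\overline P^{\,n}\overline R\|\,\Delta(\overline P^{\,n}\overline R)=O(n)$. The sum in \eqref{eq kraft} therefore diverges, contradicting Theorem \ref{kraft theorem}.

    Consequently, there are distinct positive words $u,v$ in $P,R$ whose values differ by a scalar factor. For either letter $x\in\{P,R\}$, the words $uxv$ and $vxu$ then have the same value in $\GL_2(\Q)$. If $u$ and $v$ have equal length, these two words are distinct. If, say, $u$ has length $k$ and $v$ is longer, they are distinct when $x$ differs from the $(k+1)$-st letter of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two parabolics theorem}]
    Let $P=A_1$ and $R=A_1B_\mu$. The trace of $R$ is $2+\mu\in(-2,2)$, so its eigenvalues are not real. By Theorem \ref{elliptic theorem}, two distinct positive words in $P,R$ are equal. Since $\{a,ab\}$ is a code in the free group on $a,b$, they remain distinct as words in $A_1,B_\mu$.
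\end{proof}

\begin{proof}[Proof of Corollary \ref{group corollary}]
    The matrix $A_1B_\mu^{-1}$ has trace $2-\mu\in(-2,2)$. Its $N$-th power $R$ therefore either has non-real eigenvalues or is scalar. In both cases two distinct positive words $u,v$ in $A_1^M$ and $R$ are equal, by Theorem \ref{elliptic theorem} or because the two matrices commute. The elements $a$ and $ab^{-1}$ form a basis of the free group on $a,b$, so $a^M$ and $(ab^{-1})^N$ freely generate a subgroup. Hence $uv^{-1}$ is a nontrivial relator.
\end{proof}

\begin{proof}[Proof of Proposition \ref{syllable proposition}]
    Let $\mu_j\to\mu$, where $\mu_j\ne0$ and $\sigma(G_{1,\mu_j})\le k$. We show that $\mu$ is algebraic. Both generators have infinite order, and cyclic reduction does not increase the number of syllables. So, after passing to a subsequence, there is $l\ge1$ such that for every $j$,
    \[A_1^{n_{1,j}}B_{\mu_j}^{n_{2,j}}\cdots A_1^{n_{2l-1,j}}B_{\mu_j}^{n_{2l,j}}=I\]
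    with nonzero exponents. We may also assume that for each $i$, the sequence $(n_{i,j})_j$ either is constant or tends to infinity in absolute value. Then $x_i=\lim_j1/n_{i,j}$ is rational. Dividing each syllable by its exponent and letting $j\to\infty$, we obtain
    \[\prod_{i=1}^{l}\begin{pmatrix}x_{2i-1}&1\\0&x_{2i-1}\end{pmatrix}\begin{pmatrix}x_{2i}&0\\ \mu&x_{2i}\end{pmatrix}=x_1\cdots x_{2l}\,I.\]
    The upper left entry of the product is a monic polynomial of degree $l$ in $\mu$ with rational coefficients. Thus $\mu$ is algebraic, and the closure in question is countable. The last assertion follows because the nonzero rationals of an open interval have uncountable closure.
\end{proof}

\section{Discussion and questions}\label{section discussion}
We end with four problems that our arguments leave open.
\begin{enumerate}
\item Is $S_\mu$ non-free for every rational $0<\mu<1$? This is all that remains of the semigroup conjecture. In this range the generators have nonnegative entries, so $S_\mu$ is not dense and its words do not cancel. A relation is then an exact overlap for the maps $x\mapsto x+1$ and $x\mapsto x/(\mu x+1)$ of $[0,\infty]$. The natural substitutes for bounded words are the bounded elements $u^{-1}v$ with $u,v\in S_\mu$. They are not closed under multiplication, which our proof uses in an essential way.

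\item Let $-4<\mu<0$ be rational. Is some positive word in $A_1,B_\mu$ equal to the identity? Equivalently, is $S_\mu=G_{1,\mu}$? This holds for $\mu=-1,-2,-3$, where $A_1B_\mu$ has finite order. Our proof assumes freeness in order to count words by counting matrices, so it gives no information beyond the existence of a relation.

\item How long is the shortest relation in $S_\mu$? By Theorem \ref{two parabolics theorem}, an exhaustive search terminates for every rational $-4<\mu<0$. By Proposition \ref{syllable proposition}, the number of syllables it finds is unbounded on every interval. Our proof gives no explicit upper bound. It would be interesting to know whether the number of syllables is bounded by a polynomial in the numerator and denominator of $\mu$.

\item What happens for an algebraic number $\mu$ of degree at least two, all of whose conjugates lie in $(-4,0)$? The powers of $A_1$ then grow at every real place, and the harmonic series in the proof of Theorem \ref{elliptic theorem} is replaced by a convergent one. We do not know whether $S_\mu$, or even $G_{1,\mu}$, can be free for such a parameter.
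\end{enumerate}

\begin{thebibliography}{99}

\bibitem{beardon-exponent}
A.~F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. (3) \textbf{18} (1968), 461--483.

\bibitem{beardon}
A.~F. Beardon, \emph{Pell's equation and two generator free M\"obius groups}, Bull. London Math. Soc. \textbf{25} (1993), 527--532.

\bibitem{bougerol-lacroix}
P.~Bougerol and J.~Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, Boston, 1985.

\bibitem{bourgain-yehudayoff}
J.~Bourgain and A.~Yehudayoff, \emph{Expansion in $\SL_2(\R)$ and monotone expanders}, Geom. Funct. Anal. \textbf{23} (2013), 1--41.

\bibitem{bisg}
R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208} (2017), 715--802.

\bibitem{brenner}
J.~L. Brenner, \emph{Quelques groupes libres de matrices}, C. R. Acad. Sci. Paris \textbf{241} (1955), 1689--1691.

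\bibitem{brenner-charnow}
J.~L. Brenner and A.~Charnow, \emph{Free semigroups of $2\times2$ matrices}, Pacific J. Math. \textbf{77} (1978), 57--69.

\bibitem{bfmv}
N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{buyalos}
C.~Buyalos, J.~Thadani, X.~Wang, B.~Zykoski and M.~Zshornack, \emph{A family of accumulation points of non-free rational numbers}, arXiv:2511.10422.

\bibitem{hochman-solomyak}
M.~Hochman and B.~Solomyak, \emph{On the dimension of Furstenberg measure for $\SL_2(\R)$ random matrix products}, Invent. Math. \textbf{210} (2017), 815--875.

\bibitem{jang-yi}
W.~Jang and D.~Yi, \emph{On non-freeness of groups generated by two parabolic matrices with rational parameters: limit points and the orbit test}, arXiv:2512.20524.

\bibitem{kim-koberda}
S.~Kim and T.~Koberda, \emph{Non-freeness of groups generated by two parabolic elements with small rational parameters}, arXiv:1901.06375.

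\bibitem{lyndon}
R.~C. Lyndon and J.~L. Ullman, \emph{Groups generated by two parabolic linear fractional transformations}, Canad. J. Math. \textbf{21} (1969), 1388--1403.

\bibitem{mcmillan}
B.~McMillan, \emph{Two inequalities implied by unique decipherability}, IRE Trans. Inform. Theory \textbf{2} (1956), 115--116.

\bibitem{moreira-yoccoz}
C.~G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. (2) \textbf{154} (2001), 45--96.

\bibitem{sanov}
I.~N. Sanov, \emph{A property of a representation of a free group}, Doklady Akad. Nauk SSSR \textbf{57} (1947), 657--659.

\bibitem{smilga}
I.~Smilga, \emph{New sequences of non-free rational points}, arXiv:2101.00872.

\bibitem{yaari}
R.~Yaari, \emph{Long relators in groups generated by two parabolic elements}, arXiv:2409.08086.

\end{thebibliography}

\end{document}
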